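\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Nov}[1]{\widehat{\Q G}_{#1}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\init}{in}
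\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\val}{val}

\title{Recognizing free-by-cyclic one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group $G$ is free-by-cyclic if it maps onto $\Z$ with free kernel, of finite or infinite rank. For a torsion-free one-relator group, such maps are governed by the set $\Sigma^*(G)\subset\Hom(G,\R)$ of characters whose second Novikov cohomology vanishes. We show that the complement of $\Sigma^*(G)$ is a finite union of rational polyhedral cones, and we give an algorithm which decides whether a one-relator group, on any number of generators, is free-by-cyclic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Free-by-cyclic groups}
We call a group \emph{free-by-cyclic} if it admits an epimorphism onto $\Z$ whose kernel is free. The kernel is allowed to have infinite rank. Finitely generated groups of this kind are residually finite \cite{Ba} and coherent \cite{FH}, and they play a prominent role in the theory of one-relator groups. Kielak and Linton \cite{KL} proved that one-relator groups with torsion are virtually free-by-cyclic. The same conclusion for all hyperbolic one-relator groups is obtained in \cite{OAI}, and Kharlampovich and Miasnikov \cite{KM} use this to find such a subgroup of finite index effectively.

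A more basic problem is to tell, from a presentation $G=\langle x_1,\dots,x_n\mid r\rangle$, whether $G$ itself is free-by-cyclic. If the kernel is required to be finitely generated, the answer goes back to Moldavanski\u{\i} \cite{Mo} and Brown \cite{Br}; see the survey \cite{LN}. Their criterion reads the Bieri--Neumann--Strebel invariant \cite{BNS} off the path traced by $r$. It has since grown into a theory of marked polytopes \cite{FT,Ki,JKS}. For $n\ge 3$, however, no map onto $\Z$ has finitely generated kernel, and the BNS invariant is empty. To our knowledge, the recognition problem has remained open in this range.

Our first result, proved in \S\ref{subsec:main}, settles it.

\begin{theorem}\label{thm:A}
There is an algorithm which, given a finite one-relator presentation, decides whether the group it defines is free-by-cyclic. If it is, the algorithm finds an epimorphism onto $\Z$ with free kernel.
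\end{theorem}

\subsection{Novikov cohomology}
The substitute for the BNS invariant was introduced by Fisher \cite{Fi1,Fi2}. For a torsion-free one-relator group $G$, it is the set
\[
\Sigma^*(G)=\bigl\{\chi\in\Hom(G,\R)\setminus\{0\} \bigm| H^2(G;\Nov{\chi})=0\bigr\},
\]
where $\Nov{\chi}$ is the Novikov ring. This set is open, and an epimorphism $\chi\colon G\to\Z$ has free kernel exactly when $\pm\chi\in\Sigma^*(G)$. Fisher and Linton \cite{FL} relate vanishing in a single direction to ascending HNN decompositions.

Membership in $\Sigma^*(G)$ is witnessed by one element of the group algebra. Thus the difficulty in Theorem \ref{thm:A} lies in the negative instances, where infinitely many characters have to be excluded at once. This calls for a description of the shape of $\Sigma^*(G)$.

\begin{theorem}\label{thm:B}
Let $G$ be a torsion-free one-relator group.
\begin{enumerate}
\item The complement of $\Sigma^*(G)$ in $\Hom(G,\R)$ is a finite union of closed rational polyhedral cones.
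\item There is a finite union of open rational polyhedral cones which contains an epimorphism $\chi\colon G\to\Z$ if and only if $\ker\chi$ is free.
\item Given the presentation and an epimorphism $\chi\colon G\to\Z$, one can decide whether $\chi\in\Sigma^*(G)$, and whether $\ker\chi$ is free.
\end{enumerate}
\end{theorem}

\subsection{Initial ideals and free splittings}
Let $I\subset\Q G$ be the right ideal generated by the Fox derivatives of $r$. A nonzero character $\chi$ lies outside $\Sigma^*(G)$ precisely when no element of $I$ has initial form $1$ with respect to $\chi$. The complement of $\Sigma^*(G)$ is therefore a tropical variety, attached to a one-sided ideal in a noncommutative ring. For commutative rings, polyhedrality is a theorem of Bieri and Groves \cite{BG}, and over a field it also follows from the finiteness of the Gr\"obner fan \cite{MR}.

The ring $\Q G$ is usually far from Noetherian, and we replace the Hilbert basis theorem by an argument about free splittings. To each ordering of a free abelian quotient of $G$ we attach a leading ideal. We describe this ideal by means of actions on trees, and show that it is finitely generated. When it is proper, we use the Artin--Rees lemma to extract a finite certificate, which rules out a whole cone of characters. Compactness of the space of orderings, used as in Sikora's treatment of universal Gr\"obner bases \cite{Si}, finishes the proof.

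\subsection{Organization}
In \S\ref{sect:nov} we express $\Sigma^*(G)$ in terms of cochains on free abelian covers. In \S\ref{sect:trees} we relate derivations to free splittings. The leading ideal is analyzed in \S\ref{sect:lead}, and the finite data needed for the certificates are produced in \S\ref{sect:prop}. We prove the main theorems in \S\ref{sect:cert}, and conclude in \S\ref{sect:ex} with a tropical bound and two examples.

\section{Novikov cohomology and free abelian covers}\label{sect:nov}

\subsection{One-relator groups}
If $r$ is trivial, then $G$ is free, and if $r$ is a proper power, then $G$ has torsion. Neither case needs further discussion. From now on, $G=\langle x_1,\dots,x_n\mid r\rangle$, where $r$ is nontrivial, cyclically reduced, and not a proper power. We use the following facts.
\begin{itemize}
\item The presentation complex $X$ is aspherical, and the word problem of $G$ is solvable, uniformly in $r$; see \cite{LS}.
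\item The group $G$ is locally indicable \cite{Bro}. Hence $\Q G$ is a domain whose units are the nonzero scalar multiples of group elements \cite{Hi}.
\item The ring $\mathcal U(G)$ of operators affiliated to the von Neumann algebra of $G$ has a division subring $\D$ which contains $\Q G$; see \cite{JL}.
\end{itemize}

Let $\chi\colon G\to\R$ be a nonzero character. The ring $\Nov{\chi}$ consists of the formal sums $\sum c_gg$, $c_g\in\Q$, whose support meets each set $\{\chi\le c\}$ in a finite set. For $0\ne f\in\Q G$, let $\init_\chi f$ be the sum of the terms of $f$ on which $\chi$ is smallest. Put $I=\sum_i(\partial r/\partial x_i)\,\Q G$. By asphericity, $H^2(G;\Nov{\chi})=\Nov{\chi}/I\Nov{\chi}$. Truncating in one direction and summing a geometric series in the other, we find that
\begin{equation}\label{eq:init}
\chi\in\Sigma^*(G)\iff \init_\chi f=1\ \text{ for some } f\in I .
\end{equation}
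In particular, $\Sigma^*(G)$ is open.

\subsection{Cochains on a cover}\label{subsec:cochains}
Fix an epimorphism $\pi\colon G\to Q$ onto a nontrivial free abelian group, written additively. Let $N=\ker\pi$, and let $X_N$ be the corresponding cover. The algebra $A=\Q G$ is graded by the subspaces $A_q$ spanned by $\pi^{-1}(q)$, with $A_0=\Q N$. Set $\bar A=\prod_qA_q$. Supports of elements of $\bar A$ or $\bar A^n$ will be taken in $Q$.

We identify $\alpha=(\alpha_i)\in\bar A^n$ with the $N$-equivariant cochain on $\widetilde X$ whose value on the edge from $g$ to $gx_i$ is $(g\alpha_i)_0\in\Q N$. In this way $C^1(X_N;\Q N)=\bar A^n$. Likewise $C^2(X_N;\Q N)=\bar A$, and
\[
\delta\alpha=\sum\nolimits_i(\partial r/\partial x_i)\,\alpha_i .
\]
A cell of $X_N$ covered by a cell based at $g$ is given the \emph{index} $-\pi(g)$, so that the degree $q$ part of a cochain lives on the cells of index $q$. We write $\tau_q$ for the $2$-cell of index $q$, and $Z\mapsto q+Z$ for the deck transformation which adds $q$ to all indices. Right multiplication by $g$ is an isomorphism of cochain complexes covering the translation by $\pi(g)$.

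Similarly, $C^1(X_N;\D)=(\prod_q\D z^q)^n$, where the symbols $z^q$ are central and act by translation. The inclusion $\Q N\subset\D$ of coefficients corresponds to the maps $A_q\to\D z^q$, $g\mapsto gz^q$.

A cochain $\alpha$ is \emph{closed on} a set $\Phi\subset Q$ if $(\delta\alpha)_q=0$ for all $q\in\Phi$. A \emph{test graph} is a finite connected graph $L$ with a combinatorial map to the $1$-skeleton of $X_N$. We say that $\alpha$ is \emph{exact on} $L$ if its pullback to $L$ is a coboundary.

\subsection{Free kernels}
The next result is a special case of Fisher's theorem \cite{Fi1,Fi2}. We include a short proof.

\begin{proposition}\label{prop:free}
An epimorphism $\chi\colon G\to\Z$ has free kernel if and only if $\pm\chi\in\Sigma^*(G)$.
\end{proposition}

\begin{proof}
Take $\pi=\chi$. If $\pm\chi\in\Sigma^*(G)$, there are cochains $\alpha^{+}$ and $\alpha^-$, with supports bounded below and above, respectively, such that $\delta\alpha^\pm=1$. Consider a $2$-cochain on $X_N$ with coefficients in a $\Q N$-module $M$. Its part on $\tau_q$ is the coboundary of a translate of $\alpha^\pm$, pushed forward along a homomorphism $\Q N\to M$. Use $\alpha^+$ for $q\ge0$ and $\alpha^-$ for $q<0$. The resulting sum is locally finite, so $H^2(N;M)=0$. A torsion-free group of rational cohomological dimension at most one is free \cite{Du}.

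Conversely, if $N$ is free, the boundary map $C_2(\widetilde X;\Q)\to C_1(\widetilde X;\Q)$ has a $\Q N$-linear retraction. Its components are cochains $\alpha^{(q)}$ such that $\delta\alpha^{(q)}$ is a group element of degree $q$. Each edge of $X_N$ lies in the support of only finitely many of them. Fix an interval of indices which is longer than $r$. For large $q$, the cochain $\alpha^{(q)}$ vanishes on that interval, and discarding its part below the interval does not change its coboundary. Hence $\chi\in\Sigma^*(G)$. The same argument applies to $-\chi$.
\end{proof}

\subsection{Convex subcomplexes}
By an \emph{ordering} of $Q$ we mean a total order invariant under translations. A subset of $Q$ is \emph{convex} if it is a finite intersection of initial segments of orderings. For instance, the lattice points of a polyhedron form a convex set. For $\Phi\subset Q$, let $W_\Phi\subset X_N$ be the union of the closed cells $\tau_q$ with $q\in\Phi$.

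\begin{lemma}\label{lem:convex}
If $\Phi$ is convex, the fundamental group of each component of $W_\Phi$ embeds in $N$.
\end{lemma}

\begin{proof}
It suffices to show that $W_{\Psi\cap J}\to W_\Psi$ is $\pi_1$-injective whenever $\Psi\subset Q$ and $J$ is an initial segment of an ordering. Order the edges of $X_N$ first by index and then by label. The least edge and the greatest edge of $\tau_q$ are strictly increasing functions of $q$. Identifying all vertices, we therefore obtain a staggered presentation.

A loop in $W_{\Psi\cap J}$ only involves edges which are at most the greatest edge of $\tau_q$, for some $q\in J$. Suppose it is null-homotopic in $W_\Psi$. By the Freiheitssatz for staggered presentations \cite[Prop.~II.5.2]{LS}, it is a consequence of those relators which involve only such edges. These are the $\tau_{q'}$ with $q'\in\Psi$ and $q'\le q$. Since adding edges and identifying vertices are $\pi_1$-injective operations, the loop is null-homotopic in $W_{\Psi\cap J}$.
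\end{proof}

\section{Trees and derivations}\label{sect:trees}

\subsection{Free splittings}\label{subsec:split}
Let $K$ be a torsion-free group. By a \emph{$K$-tree} we always mean a simplicial tree on which $K$ acts without inversions and \emph{with trivial edge stabilizers}. A subgroup is \emph{elliptic} if it fixes a vertex. A tree $T'$ \emph{dominates} $T$ if every subgroup elliptic in $T'$ is elliptic in $T$. We recall four standard facts.

\begin{itemize}
\item[(T1)] For each vertex $x$ there is a decomposition $K=K_x*K'$ such that every elliptic subgroup is conjugate into one of the two factors.
\item[(T2)] Given $K$-trees $T$ and $T'$, there is a $K$-tree whose elliptic subgroups are those elliptic in both. It is obtained by blowing up each vertex $x$ of $T$, using the action of $K_x$ on $T'$.
\item[(T3)] If $K$ is generated by finitely many elements and finitely many elliptic subgroups, then $T$ has an invariant subtree with finitely many orbits of edges. We then say that $(K,T)$ is \emph{of finite type}. In this case
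\begin{equation}\label{eq:kurosh}
K=P_1*\dots*P_s*F(y_1,\dots,y_t),
\end{equation}
where the $P_i$ represent the conjugacy classes of nontrivial vertex stabilizers. We put $\mu(K,T)=s+2t$.
\item[(T4)] Suppose that $K$ is generated by a finite set together with a finite family $\cA$ of subgroups. Grushko's theorem bounds $\mu$ on the $K$-trees in which the members of $\cA$ are elliptic. A tree attaining the maximum is a \emph{Grushko tree relative to $\cA$}. Each of its vertex groups $P$ is generated by finitely many elements and finitely many conjugates of members of $\cA$. Moreover, $P$ fixes a vertex in any $P$-tree in which all such conjugates lying in $P$ are elliptic.
\end{itemize}

\begin{lemma}\label{lem:mu}
Let $(K,T)$ and $(K,T')$ be of finite type, with $T'$ dominating $T$. Then $\mu(K,T')\ge\mu(K,T)$. If equality holds, the two trees have the same elliptic subgroups.
\end{lemma}

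\begin{proof}
Let \eqref{eq:kurosh} be the decomposition given by $T$. The action on $T'$ writes $P_i$ as a free product of $s_i$ nontrivial vertex groups of $T'$ and a free group of rank $t_i$. Then $\mu(K,T')=2t+\sum_i(s_i+2t_i)$. Each summand $s_i+2t_i$ is at least $1$, with equality only if $P_i$ is elliptic in $T'$.
\end{proof}

\begin{theorem}[Touikan \cite{To}]\label{thm:touikan}
Given a finite presentation of a torsion-free group, a solution to its word problem, and finite generating sets for a finite family $\cA$ of subgroups, one can decide whether the group is a nontrivial free product in which each member of $\cA$ is conjugate into a factor.
\end{theorem}

When such a decomposition exists, it can be found by enumerating Tietze transformations and conjugating elements. Iterating, and recognizing the infinite cyclic factors by means of the word problem, one computes the decomposition \eqref{eq:kurosh} of a Grushko tree relative to $\cA$. Normal forms then decide whether a given finitely generated subgroup is elliptic.

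\subsection{Derivations}
Let $M$ be a left $\Q K$-module and $T$ a $K$-tree. A \emph{$T$-derivation} is a derivation $d\colon K\to M$ which is inner on each elliptic subgroup.

\begin{lemma}\label{lem:der}
Let $v$ be a vertex of $T$.
\begin{enumerate}
\item Up to inner derivations, the $T$-derivations are the maps $g\mapsto c([v,gv])$, where $c$ is an equivariant $M$-valued $1$-cochain on $T$.
\item If every $T$-derivation $K\to\Q K$ is inner on a finitely generated subgroup $P$, then $P$ is elliptic.
\item If $M$ is free and $d\colon K\to M$ is any derivation, there is a $K$-tree whose elliptic subgroups are exactly those on which $d$ is inner.
\end{enumerate}
\end{lemma}

\begin{proof}
A derivation defines an affine action on $M$, and it is inner on a subgroup exactly when that subgroup has a fixed point. For a $T$-derivation there is thus an equivariant map from the vertices of $T$ to this affine space. Its coboundary is the cochain in (1). The converse is clear.

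For (2), let $c$ be the tautological cochain, with values in the free module $C_1(T;\Q)$. Only finitely many components of the resulting derivation are nonzero on $P$, so it is inner on $P$. Hence $P$ has a bounded orbit.

Part (3) is the Almost Stability Theorem of Dicks and Dunwoody \cite[Thm.~III.8.5]{DD}, by which the affine space is the vertex set of a tree on which $K$ acts with finite edge stabilizers.
\end{proof}

\subsection{Attaching the last cell}\label{subsec:last}
Let $\Phi\subset Q\setminus\{0\}$ be such that both $\Phi$ and $\Phi\cup\{0\}$ are convex. Let $Y$ be the component of $W_\Phi\cup\partial\tau_0$ containing $\partial\tau_0$. Put $\Pi=\pi_1(Y)$, and let $w\in\Pi$ be the class of $\partial\tau_0$. By Lemma \ref{lem:convex}, the group $H=\Pi/\ncl{w}$ embeds in $N$.

The complex $Y$ is built from finitely many components of $W_\Phi$ by adding finitely many vertices and edges. This gives a $\Pi$-tree $T_0$ whose vertex groups embed in $N$. In particular, $\Pi$ is locally indicable. We have $w\ne1$, for otherwise $\widetilde X$ would carry a nonzero $2$-cycle. Since $w$ dies in $N$, it is hyperbolic in $T_0$.

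A cochain $\alpha$ closed on $\Phi$ defines a derivation $d\colon\Pi\to\Q N$ with $d(w)=(\delta\alpha)_0$. Conversely, a cocycle on $Y$ extends by zero to a cochain closed on $\Phi$. For a subgroup $C\le\Pi$ containing $w$ and a $C$-tree $T$, consider the right ideal
\[
U(C,T)=\{d(w)\mid d\colon C\to\Q N\text{ is a $T$-derivation}\}\subset\Q N .
\]
Inner derivations vanish at $w$. Suppose that $C$ is decomposed as in \eqref{eq:kurosh}. A $T$-derivation is then specified by $s+t$ arbitrary parameters: elements $m_i$ such that $d(p)=(p-1)m_i$ on $P_i$, and the values $d(y_j)$. If $s\ge1$, we subtract an inner derivation so as to make $m_1=0$. This leaves $\kappa$ parameters, where $\kappa=s+t-1$ if $s\ge1$ and $\kappa=t$ if $s=0$. Setting one of them equal to $1$ and the others to $0$, we obtain $\kappa$ \emph{basic derivations}, whose values at $w$ generate $U(C,T)$.

\begin{definition}
Let $C$ be a free factor of $\Pi$ containing $w$. We say that $w$ \emph{fills} $(C,T)$ if this pair is of finite type, $w$ is hyperbolic in $T$, and $C$ fixes a vertex in every $C$-tree in which $w$ and all $T$-elliptic subgroups of $C$ are elliptic.
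\end{definition}

The next proposition is a relative form of the classical criterion for a one-relator group to be freely indecomposable. It rests on the Freiheitssatz of Brodski\u{\i} and Howie \cite{Bro,Ho}: if $P$ and $P'$ are locally indicable and $w\in P*P'$ is not conjugate into $P$, then $P$ embeds in $(P*P')/\ncl{w}$.

\begin{proposition}\label{prop:fill}
Suppose that $w$ fills $(C,T)$.
\begin{enumerate}
\item If $M$ is a free $\Q H$-module, every $T$-derivation $d\colon C\to M$ with $d(w)=0$ is inner.
\item The vector space $U(C,T)\otimes_{\Q N}\Q$ has dimension $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The derivation descends to $\bar C=C/\ncl{w}$, which is a free factor of $H$. Let $S$ be the $\bar C$-tree given by Lemma \ref{lem:der}(3). We must show that $C$ fixes a vertex of $S$.

Consider the $C$-trees $T'$ which are dominated by $T$, have finitely many orbits of edges, and admit an equivariant simplicial map $\varphi\colon T'\to S$. A subdivision of a suitable subtree of $T$ is one such. Choose $T'$ with the fewest orbits of edges. Then $\varphi$ collapses no edge.

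Suppose that $w$ is hyperbolic in $T'$. As $w$ acts trivially on $S$, the map $\varphi$ is not injective. Hence two distinct edges $e,e'$ issuing from a vertex $v$ have the same image. If they lay in different orbits, folding them (see \cite{BF}) would produce a tree with trivial edge stabilizers and fewer orbits of edges. Thus $e'=ge$ for some $g\ne1$. This element stabilizes an edge of $S$, so it lies in $\ncl{w}$ and acts trivially on $S$. It therefore matches the orientations of $e$ and $e'$, and fixes $v$. This contradicts the Freiheitssatz for the free factor $C_v$.

So $w$ is elliptic in $T'$. By the filling property, $C$ fixes a vertex of $T'$, and hence a vertex of $S$.

(2) By (1), the relations among the $\kappa$ generators of $U(C,T)$ come from inner derivations. If $s\ge1$, there are none, because each $P_i$ embeds in $N$ and so fixes no nonzero element of $\Q N$. If $s=0$, they have the form $((y_j-1)m)_j$, and vanish under the augmentation.
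\end{proof}

\begin{lemma}\label{lem:CT}
To each $\Pi$-tree $T$ in which $w$ is hyperbolic one can assign a subgroup $C_T\le\Pi$ with the following properties.
\begin{enumerate}
\item The element $w$ fills $(C_T,T)$.
\item Every $T$-derivation of $C_T$ with values in a $\Pi$-module extends to a $T$-derivation of $\Pi$.
\item If $T'$ dominates $T$, then $C_{T'}\le C_T$, and $w$ fills $(C_{T'},T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Collapse in $T$ all translates of the axis of $w$, and let $C^0$ be the stabilizer of the vertex fixed by $w$. The pair $(C^0,T)$ is of finite type. Blow up that vertex equivariantly, using a Grushko tree of $C^0$ relative to $\langle w\rangle$ and the vertex groups of $(C^0,T)$. The result is a $\Pi$-tree $S$ dominated by $T$. Let $C_T$ be the stabilizer of the vertex of $S$ fixed by $w$.

Property (1) follows from (T4). For (2), write $\Pi=C_T*C'$ as in (T1), and extend by zero on $C'$. For (3), the filling property shows that $C_{T'}$ fixes a vertex of $S$, which must be the one fixed by $w$. The last assertion holds because $T'$-elliptic subgroups are $T$-elliptic.
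\end{proof}

\section{The leading ideal of an ordering}\label{sect:lead}

Throughout this section and the next, we fix an ordering $<$ of $Q$.

\subsection{Admissible supports}
A \emph{positive monoid} is a submonoid $\Theta\subset Q$ generated by finitely many positive elements. A subset of $Q$ is \emph{admissible} if it lies in $J+\Theta$, with $J$ finite and $\Theta$ a positive monoid. Finite unions and sums of admissible sets are admissible.

No nontrivial sum of positive elements vanishes, so for each $\Theta$ there is a homomorphism $\lambda\colon Q\to\Z$ which is positive on $\Theta\setminus\{0\}$. Its sublevel sets in $J+\Theta$ are finite. By Dickson's lemma, each subset $\Omega$ of $J+\Theta$ lies in $J'+\Theta$ for some finite $J'\subset\Omega$. Consequently, a nonempty admissible set has a least element, and an admissible set of nonnegative elements lies in a positive monoid.

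The elements of $\bar A$ with admissible support form a ring $\widehat A$. We call the cochains in $\widehat A^n$ admissible, and define the \emph{leading ideal} to be the right ideal
\[
U=\bigl\{(\delta\alpha)_0\bigm|\alpha\in\widehat A^n\text{ is closed on }\{q<0\}\bigr\}\subset\Q N .
\]

\subsection{Admissible trees}
We apply \S\ref{subsec:last} with $\Phi=\{q<0\}$, and write $W^-=W_\Phi$. Given a complex $Z$ and a set of edges $E$, let $Z_E$ be the subcomplex obtained by deleting the edges in $E$ and the $2$-cells which pass through them. Let $\cT$ be the class of $\Pi$-trees $T$ dominating $T_0$ such that, for some $E$ with admissible set of indices, the fundamental groups of the components of $Y_E$ have elliptic images. It contains $T_0$, and by (T2) it is directed under domination. The phrase ``for all large $T$'' refers to this preorder.

\begin{lemma}\label{lem:adm}
If $T\in\cT$, then the cohomology class of any $T$-derivation of $\Pi$ is represented by a cocycle on $Y$ with admissible support. Conversely, a cocycle on $Y$ with admissible support and coefficients in a free $\Q H$-module $M$ defines a $T$-derivation, for some $T\in\cT$.
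\end{lemma}

\begin{proof}
The class of a $T$-derivation restricts to zero on $Y_E$, and so comes from a cocycle of the pair $(Y,Y_E)$.

For the converse, choose a surjection $\widetilde M\to M$ from a free $\Q\Pi$-module. Over each component of $W^-$ contained in $Y$, this surjection of local systems splits, since $M$ is free over the fundamental group of that component. Lift the cocycle by means of these splittings. On the remaining edges lift it arbitrarily, with zero lifted to zero. We get an $\widetilde M$-valued cocycle with the same support. Now apply Lemma \ref{lem:der}(3) and (T2).
\end{proof}

Thus $U=\bigcup_{T\in\cT}U(\Pi,T)$. Put $C_\infty=\bigcap_{T\in\cT}C_T$.

\begin{lemma}\label{lem:Cinf}
A cocycle on $Y\cup\tau_0$ with admissible support and coefficients in a free $\Q H$-module defines a derivation which is inner on $C_\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:adm}, it is a $T$-derivation for some $T\in\cT$. It vanishes at $w$, so it is inner on $C_T$, by Proposition \ref{prop:fill}.
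\end{proof}

\subsection{A bound on the rank}
Let $T\in\cT$, and let $\sigma=[v,wv]$ be a fundamental segment of the axis of $w$. The set $\Lambda$ of elements of $\Pi$ which carry some edge of $\sigma$ to an edge of $\sigma$ is finite. Define
\[
D_T=\langle w,\ \Lambda\cap C_\infty\rangle\le C_\infty .
\]
This is a finitely generated group, and $D_T\sigma$ is a subtree of $T$.

\begin{lemma}\label{lem:extend}
For all large $T''\in\cT$, every $T$-derivation of $D_T$ with values in a $\Pi$-module extends to a $T$-derivation of $C_{T''}$, and then to a $T''$-derivation of $\Pi$. In particular, $U(D_T,T)=U(C_{T''},T)$.
\end{lemma}

\begin{proof}
For large $T''$ we have $\Lambda\cap C_{T''}=\Lambda\cap C_\infty$. Distinct $D_T$-orbits of edges in $D_T\sigma$ then lie in distinct $C_{T''}$-orbits. Hence every $D_T$-equivariant cochain on $D_T\sigma$ extends to a $C_{T''}$-equivariant cochain on $T$. Apply Lemmas \ref{lem:der}(1) and \ref{lem:CT}(2).
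\end{proof}

\begin{lemma}\label{lem:rank}
For each $T\in\cT$ and all large $T''\in\cT$, we have $\mu(C_{T''},T)\le 2n+4$.
\end{lemma}

\begin{proof}
Take $T''$ as in Lemma \ref{lem:extend}, and let $R$ be a test graph in $Y$ whose fundamental group maps onto $D_T$.

Let $q<0$. The connected complex $q+(Y\cup\tau_0)$ lies in $W^-$, so it is either disjoint from $Y$ or contained in $Y$. We claim that in the second case the subgroup of $\Pi$ carried by $q+R$ is elliptic in $T''$. Translation by $q$ induces a homomorphism $H\to\Pi$, which is injective by Lemma \ref{lem:convex}. Represent a $T''$-derivation $\Pi\to\Q\Pi$ by a cocycle with admissible support, and pull it back to $Y\cup\tau_0$. Its coefficients become a free $\Q H$-module, so by Lemma \ref{lem:Cinf} it is exact on $R$. The claim now follows from Lemma \ref{lem:der}(2).

Decompose $(D_T,T)$ as in \eqref{eq:kurosh}. The $T$-derivations $D_T\to\D$ form a right $\D$-vector space of dimension $s+t$, in which the inner ones have dimension at most one. Extend them to $T''$-derivations of $\Pi$, represent these by cocycles on $Y$, and extend the cocycles by zero. We obtain $s+t-1$ cochains $a_j\in C^1(X_N;\D)$ whose classes in $H^1(R;\D)$ are independent. By the claim, they are exact on $q+R$ for all $q<0$.

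Let $J\subset Q$ be finite. The cochains $a_jz^q$ with $q\in J$ remain independent when restricted to the union of the graphs $q+R$, $q\in J$. Indeed, given a linear relation, restrict it to $q+R$ for the least $q$ that occurs. Counting edges, we get
\[
(s+t-1)\,|J|\le n\,|J+J_0|,
\]
where $J_0$ is the set of indices of the edges of $R$. Letting $J$ run through large cubes gives $s+t\le n+1$.

Thus $U(C_{T''},T)=U(D_T,T)$ is generated by $n+1$ elements. By Proposition \ref{prop:fill}(2), the number $\kappa$ attached to $(C_{T''},T)$ is at most $n+1$. Finally, $\mu\le2(\kappa+1)$.
\end{proof}

\subsection{Finite generation}

\begin{theorem}\label{thm:stable}
There is a tree $T\in\cT$ such that the vertex groups of $(D_T,T)$ are elliptic in every tree of $\cT$. For this tree, $U=U(D_T,T)$.
\end{theorem}

\begin{proof}
Let $m(T)$ be the upper limit of $\mu(C_{T''},T)$ as $T''$ runs through the directed class $\cT$. By Lemma \ref{lem:rank}, we may choose $T$ so that $m(T)$ is maximal. Let $T'\in\cT$ dominate $T$. There is a tree $T''\in\cT$ dominating $T'$ such that
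\[
\mu(C_{T''},T')\le m(T')\le m(T)=\mu(C_{T''},T).
\]
By Lemma \ref{lem:mu}, the group $C_{T''}$ has the same elliptic subgroups in $T$ and in $T'$. Since $D_T\le C_{T''}$ and $\cT$ is directed, the first assertion follows. It implies that $U\subset U(D_T,T)$. The opposite inclusion comes from Lemma \ref{lem:extend}.
\end{proof}

We restate this in terms of cochains. Call a test graph in $W^-$ \emph{rigid} if every admissible cochain closed on $\{q<0\}$ is exact on it.

\begin{corollary}\label{cor:data}
There exist a test graph $R$, rigid test graphs $R_1,\dots,R_s$ with nontrivial images in $N$, a finite set $\Psi_0$ of negative elements, and admissible cochains $\beta_1,\dots,\beta_\kappa$ closed on $\{q<0\}$, with the following properties.
\begin{enumerate}
\item Every admissible cochain closed on $\{q\le0\}$ is exact on $R$.
\item If $\alpha\in\bar A^n$ is closed on $\Psi_0$ and exact on each $R_i$, then $(\delta\alpha)_0\in U$. If moreover $(\delta\alpha)_0=0$, then $\alpha$ is exact on $R$.
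\item The elements $u_j=(\delta\beta_j)_0$ generate $U$. If $s\ge1$, the classes of the $\beta_j$ in $H^1(R;\D)$ are linearly independent.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $T$ from Theorem \ref{thm:stable}, and decompose $D=D_T$ as in \eqref{eq:kurosh}. Each $P_i$ is finitely generated and elliptic in $T_0$. Up to conjugacy, it is therefore the group carried by a test graph $R_i$ in $W^-$, which is rigid by Lemma \ref{lem:adm}. Form $R$ by joining the $R_i$ to the base point with suitable arcs and adding loops for the $y_j$. Choose a loop in $R$ representing $w$, and let $\Psi_0$ index the cells used in a homotopy in $Y$ from this loop to $\partial\tau_0$.

Part (1) is Lemma \ref{lem:Cinf}. A cochain as in (2) defines a $T$-derivation $d$ of $D$ with $d(w)=(\delta\alpha)_0$. By Lemmas \ref{lem:extend} and \ref{lem:adm}, the class of $d$ also comes from an admissible cochain closed on $\{q<0\}$. Together with (1), this proves (2).

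For (3), let the $\beta_j$ represent the basic derivations of $D$ in the same way. If $s\ge1$, these derivations are independent modulo inner ones over $\D$, because no $P_i$ fixes a nonzero element of $\D$.
\end{proof}

We fix these data, along with a positive monoid $\Theta$ containing the supports of all the $\delta\beta_j$.

\begin{lemma}\label{lem:div}
Every $\alpha\in\widehat A^n$ can be written as $\alpha=\sum_j\beta_jc_j+\zeta$, where $\zeta\in\widehat A^n$, $\delta\zeta=0$, and $\supp c_j\subset\supp(\delta\alpha)+\Theta$.
\end{lemma}

\begin{proof}
For each $q$, choose a linear complement $B_q$ to $UA_q=\sum_ju_jA_q$ in $A_q$. Choose $\lambda\colon Q\to\Z$ which is positive on $\Theta\setminus\{0\}$ and has finite sublevel sets in $\supp(\delta\alpha)+\Theta$. By induction on $\lambda(q)$, we find $c_j$ and $f$, supported in this set, such that
\[
\delta\alpha=\sum\nolimits_j(\delta\beta_j)c_j+f,\qquad f_q\in B_q\ \text{ for all }q .
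\]
Then $f=\delta\zeta$, where $\zeta=\alpha-\sum\beta_jc_j$. Suppose that $f\ne0$. Let $q$ be the least element of its support, and let $\pi(g)=q$. The cochain $\zeta g^{-1}$ shows that $f_qg^{-1}\in U$. Hence $f_q\in UA_q\cap B_q=0$, a contradiction.
\end{proof}

\section{Propagation of exactness}\label{sect:prop}

Rigidity of $R_i$ is a statement about an infinite complex. In this section we show that it has a finite explanation: after the graphs are enlarged, exactness on them is forced by exactness on finitely many of their negative translates. We assume that $s\ge1$, as there is nothing to prove otherwise.

\subsection{Two lemmas}
A \emph{negative cone} is the set $\Gamma$ of lattice points in the convex cone spanned by finitely many negative elements of $Q$. It is a finitely generated monoid, and $\Gamma'=\Gamma\setminus\{0\}$ is a convex set of negative elements.

Let $\K$ be a division ring. A \emph{linear form} on $(\prod_q\K z^q)^n$ is a finite left linear combination of coordinate functions. We write $\varphi^q$ for the translate $a\mapsto\varphi(az^{-q})$ of a form $\varphi$. When $\K=\D$, exactness on a given test graph amounts to the vanishing of finitely many linear forms.

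\begin{lemma}\label{lem:krull}
Let $\Gamma$ be a negative cone, and let $\varphi_1,\dots,\varphi_m,\psi$ be linear forms. Suppose that $\psi(a)=0$ for every finitely supported $a$ which is killed by all $\varphi_l^q$ with $q\in\Gamma'$. Then $\psi$ is a finite linear combination of the forms $\varphi_l^q$ and $\psi^q$ with $q\in\Gamma'$.
\end{lemma}

\begin{proof}
Let $M$ be the span of the $\Gamma$-translates of the coordinate functions occurring in the given forms. It is a finitely generated module over the Noetherian ring $\K[\Gamma]$. Let $\m$ be the ideal spanned by $\Gamma'$, and put $B=\sum_l\m\varphi_l$.

For each $k$, the submodule $\m^kM$ contains all but finitely many of the coordinate functions in $M$. Every linear functional on $M/(B+\m^kM)$ is therefore evaluation at a finitely supported $a$. By hypothesis, $\psi\in B+\m^kM$ for all $k$.

Since $\m$ is generated by finitely many central elements, the Artin--Rees lemma holds for it, with the usual proof. Applied to the submodule of $M/B$ generated by $\psi$, it gives $\psi\in B+\m\psi$.
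\end{proof}

The second lemma combines familiar facts about $\ell^2$-cohomology; compare \cite{BV,PT}.

\begin{lemma}\label{lem:l2}
Let $P\le N$ be finitely generated and not cyclic. A derivation $d\colon P\to\Q N$ which becomes inner over $\D$ is inner.
\end{lemma}

\begin{proof}
Suppose that $d$ is not inner. By Lemma \ref{lem:der}(3), the torsion-free group $P$ is a nontrivial free product, and so it is not amenable. Hence, for a finite generating set $S$, there is a constant $c$ such that $\|\xi\|\le c\sum_{g\in S}\|(g-1)\xi\|$ for all $\xi\in\ell^2G$.

Write $d(g)=(g-1)m$ with $m\in\D\subset\mathcal U(G)$, and let $e_k$ be the spectral projection of $|m|$ for the interval $[0,k]$. Then $\|me_k\|_2\le c\sum_{g\in S}\|d(g)\|_2$ for all $k$, whence $m\in\ell^2G$.

Consider the graph on $G$ with edges joining $h$ to $gh$, for $g\in S$. All its components are infinite, and $m$ is constant along all but finitely many edges. Deleting those edges leaves only finitely many finite components, and $m$ vanishes on the infinite ones. Thus $m\in\C G$. Applying a $\Q P$-linear retraction $\C G\to\Q N$, we see that $d$ is inner after all.
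\end{proof}

\subsection{Non-cyclic subgroups}

\begin{proposition}\label{prop:noncyc}
Let $L$ be a rigid test graph whose fundamental group has non-cyclic image in $N$. There is a finite set $\Psi$ of negative elements with the following property. If $\alpha\in\bar A^n$ is closed on $\Psi$, and exact on $q+L$ and $q+R_i$ for all $q\in\Psi$ and all $i$, then $\alpha$ is exact on $L$.
\end{proposition}

\begin{proof}
For $a\in C^1(X_N;\D)$, put $\rho_L(a)=\sum_q[az^{-q}]\,z^q$, where the bracket denotes the class in $H^1(L;\D)$. The coefficient of $z^q$ vanishes exactly when $a$ is exact on $q+L$. Define $\rho_R$ in the same way. On cochains with admissible support, both maps commute with right multiplication by series with admissible support.

By rigidity and Corollary \ref{cor:data}, the support of $\rho_L(\beta_j)$ is positive, the support of $\rho_R(\beta_j)$ is nonnegative, and the constant terms of the $\rho_R(\beta_j)$ are independent. For the same reasons, both maps kill every admissible cocycle in $\widehat A^n$. The supports just mentioned are admissible, so we may choose a negative cone $\Gamma$ such that $-\Gamma$ contains them.

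Let $a\in C^1(X_N;\D)$ have finite support. Apply Lemma \ref{lem:div} to the standard basis of $A^n$, and multiply on the right by the entries of $a$. This yields series $c_j$ over $\D$, with admissible support, such that
\[
\rho_R(a)=\sum\nolimits_j\rho_R(\beta_j)c_j,\qquad \rho_L(a)=\sum\nolimits_j\rho_L(\beta_j)c_j .
\]
Suppose that $a$ is exact on $q+R$ for all $q\in\Gamma'$. Then all the $c_j$ vanish on $\Gamma'$. Indeed, if $q$ were the least element of $\Gamma'$ in one of their supports, the coefficient of $z^q$ in $\rho_R(a)$ would be a nontrivial combination of the constant terms of the $\rho_R(\beta_j)$. It follows that the constant term of $\rho_L(a)$ is zero, that is, $a$ is exact on $L$.

By Lemma \ref{lem:krull}, there is a finite set $\Psi_1\subset\Gamma'$ such that any $\D$-valued cochain which is exact on $q+R$ and $q+L$ for all $q\in\Psi_1$ is exact on $L$. Put $\Psi=\Psi_1\cup(\Psi_1+\Psi_0)$, and let $\alpha$ be as in the statement. By Corollary \ref{cor:data}(2), it is exact on $q+R$ for $q\in\Psi_1$. Hence it is exact on $L$ over $\D$, and Lemma \ref{lem:l2} completes the proof.
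\end{proof}

\subsection{Cyclic subgroups}
An infinite cyclic subgroup of $G$ has no cohomology with coefficients in $\D$, so here a different argument is needed.

\begin{proposition}\label{prop:cyc}
Suppose that $\pi_1(R_i)$ has cyclic image in $N$. Then at least one of the following holds.
\begin{enumerate}
\item $R_i$ is a subgraph of a rigid test graph with non-cyclic image in $N$.
\item There is a finite set $\Psi$ of negative elements such that any $\alpha\in\bar A^n$ which is closed on $\Psi$, and exact on $q+R_i$ for all $q\in\Psi$, is exact on $R_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} The elements $q$ such that some $\beta_j$ is not exact on $q+R_i$ form an admissible set of positive elements. Choose a negative cone $\Gamma$ such that $-\Gamma$ contains this set and $\Theta$, and such that $R_i$ lies in $W_{\Gamma'}$.

Let $\alpha$ have finite support and be closed on $\Gamma'$, and decompose it as in Lemma \ref{lem:div}. The set $\supp(\delta\alpha)+\Theta$ misses $\Gamma'$, so each $c_j$ vanishes on $\Gamma'$. Hence each $\beta_jc_j$ is exact on $R_i$. So is $\zeta$, by rigidity. Thus $\alpha$ is exact on $R_i$. Since $\Gamma+\Gamma'\subset\Gamma'$, it is in fact exact on $q+R_i$ for every $q\in\Gamma$.

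\emph{Step 2.} Let $Z$ be the component of $W_{\Gamma'}$ containing $R_i$, and put $K=\pi_1(Z)\le N$. Let $p$ be a loop in $R_i$ generating its image in $K$. For a finite set of edges $E$, let $S_E$ be a Grushko tree of $K$ relative to the groups carried by the finitely many components of $Z_E$. Any $S_E$-derivation is represented by a cocycle supported in $E$. By Step 1 and Lemma \ref{lem:der}(2), the loop $p$ is elliptic in $S_E$, and so are those of its $\Gamma$-translates which lie in $Z$.

Let $K_E$ be the stabilizer of the vertex fixed by $p$. These groups decrease as $E$ grows; let $K_\infty$ be their intersection. By Lemma \ref{lem:der}(3) and (T4), a $\Q N$-valued cocycle on $Z$ supported in $E$ defines a derivation which is inner on $K_E$. An admissible cochain is nonzero on only finitely many edges of $Z$. Therefore, every test graph in $Z$ which carries a subgroup of $K_\infty$ is rigid. If $K_\infty$ is not locally cyclic, we obtain (1). From now on, we assume that it is locally cyclic.

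\emph{Step 3.} We show that every finitely supported cocycle $a$ on $Z$ with constant coefficients $\Z$ vanishes on $p$. Suppose that $a(p)\ne0$, so that $a\colon K\to\Z$ is injective on $K_\infty$.

Integrate $a$ to an equivariant function $\widetilde Z\to\R$ which is integral at the vertices, constant on the cells missing $\supp a$, and transverse to $\frac12+\Z$. The preimage of $\frac12+\Z$ is a disjoint union of tracks, whose image in $Z$ is compact. The group $K$ acts on the dual tree $B$, with finitely generated edge stabilizers. All vertex and edge stabilizers lie in $\ker a$. Thus $p$ is hyperbolic in $B$, while the groups carried by $Z_E$ are elliptic whenever $E\supset\supp a$.

Let $e$ be an edge on the axis of $p$, with stabilizer $K_e$. The groups $K_e\cap K_E$ form a decreasing family of free factors of $K_e$. By Grushko's theorem, they are equal to $K_e\cap K_\infty=1$ for large $E$. Collapse all edges of $B$ outside the $K_E$-orbit of $e$. We get a $K_E$-tree with trivial edge stabilizers and no fixed vertex, contradicting (T4).

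\emph{Step 4.} Apply Lemma \ref{lem:krull} with $\K=\Q$ and constant coefficients, taking for $\varphi$ and $\psi$ the evaluations on $\partial\tau_0$ and on $p$. By Step 3, the loop $p$ is rationally homologous in $W_{\Gamma'}$ to a linear combination of translates $q+p$, with $q$ in a finite set $\Psi_1\subset\Gamma'$. Choose a finite convex set $\Psi$ with $\Psi_1\subset\Psi\subset\Gamma'$, such that $W_\Psi$ contains this homology, the graph $R_i$, and the graphs $q+R_i$ for $q\in\Psi_1$.

Suppose that $\alpha$ violates (2) for this $\Psi$. Let $K'\le K$ be the fundamental group of the component of $W_\Psi$ containing $p$. By Lemma \ref{lem:der}(3), there is a $K'$-tree $T^*$ in which $p$ is hyperbolic, while the loops $q+p$, $q\in\Psi_1$, lying in that component are elliptic. Let $\sigma$ be a fundamental segment of the axis of $p$. Only finitely many elements of $K'$ carry an edge of $\sigma$ to an edge of $\sigma$. Choose $E$ so large that those of them which lie in $K_E$ lie in $K_\infty$. They then commute with $p$, and so preserve its oriented axis.

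Fix an edge of $\sigma$. Counting signed crossings of its $(K'\cap K_E)$-orbit defines a homomorphism $\theta\colon K'\cap K_E\to\Z$. It vanishes on the elements which are elliptic in $T^*$, and $\theta(p)\ne0$ because all crossings of $\sigma$ have the same sign. Write $K'=(K'\cap K_E)*K''$, by applying (T1) to the action on $S_E$, and extend $\theta$ by zero on $K''$ and on the other components of $W_\Psi$. The loops $q+p$ considered above are elliptic in both $S_E$ and $T^*$, so $\theta$ vanishes on $q+p$ for all $q\in\Psi_1$. This contradicts the homology relation.
\end{proof}

Combining the two propositions, we reach the goal of this section.

\begin{theorem}\label{thm:prop}
There are test graphs $L_i\supset R_i$ in $W^-$, for $1\le i\le s$, and a finite set $\Psi$ of negative elements, with the following property. If $\alpha\in\bar A^n$ is closed on $\Psi$, and exact on $q+L_i$ for all $q\in\Psi$ and all $i$, then $\alpha$ is exact on every $L_i$.
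\end{theorem}

\begin{proof}
If $R_i$ lies in a rigid test graph with non-cyclic image, let $L_i$ be that graph and use Proposition \ref{prop:noncyc}. Otherwise, put $L_i=R_i$ and use Proposition \ref{prop:cyc}(2). Take the union of the resulting finite sets.
\end{proof}

\section{Certificates and the main results}\label{sect:cert}

\subsection{Certificates}
The following notion involves only finite data, and makes no reference to an ordering.

\begin{definition}
Let $\Delta$ be a lattice polytope in $Q\otimes\R$ having $0$ as a vertex, and suppose that $\Phi=(\Delta\cap Q)\setminus\{0\}$ is nonempty. Let $L_1,\dots,L_s$ be test graphs in $W_\Phi$, where $s\ge0$. These data form a \emph{certificate} if every $\alpha\in\bar A^n$ closed on $\Phi$ satisfies the following conditions.
\begin{itemize}
\item[(C1)] If $\alpha$ is exact on all those graphs $q+L_i$, $q\in\Phi$, which lie in $W_\Phi$, then it is exact on every $L_i$.
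\item[(C2)] If $\alpha$ is exact on every $L_i$, then $(\delta\alpha)_0\ne1$.
\end{itemize}
The \emph{cone} of the certificate is $\{\chi\in\Hom(Q,\R)\mid\chi\le0\text{ on }\Phi\}$.
\end{definition}

\begin{proposition}\label{prop:sound}
The cone of a certificate is disjoint from $\Sigma^*(G)$.
\end{proposition}

\begin{proof}
Since $\Sigma^*(G)$ is open and $0$ is a vertex of $\Delta$, it suffices to treat characters $\chi$ which are negative on $\Phi$. Suppose that such a $\chi$ lies in $\Sigma^*(G)$. By \eqref{eq:init}, there is a finitely supported $\alpha$ with $\init_\chi(\delta\alpha)=1$.

We claim that $\alpha$ is exact on $q+L_i$ whenever $\chi(q)\le0$. There are only finitely many counterexamples; if there are any, take one with $\chi(q)$ minimal. Then $\alpha$ is closed on $q+\Phi$, and exact on $q+q'+L_l$ for all $q'\in\Phi$ and all $l$. This contradicts (C1), translated by $q$. Taking $q=0$ in the claim, we contradict (C2).
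\end{proof}

\begin{proposition}\label{prop:check}
One can decide whether given data form a certificate.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:convex}, the fundamental groups of the components of the finite complex $W_\Phi$ embed in $G$. Thus we can solve the word problem in them, and also in the group $\Pi$ attached to $\Phi$ in \S\ref{subsec:last}. Theorem \ref{thm:touikan} applies to all these groups and to their free factors.

By Lemma \ref{lem:der} and (T4), condition (C1) says that the group carried by each $L_i$ is elliptic in a Grushko tree of its component, relative to the translates lying in that component. This is decidable.

For (C2), let $\cA$ be the family of subgroups of $\Pi$ carried by those $L_i$ which lie in $Y$. Compute a Grushko decomposition of $\Pi$ relative to $\cA$ and $\langle w\rangle$, and let $C$ be the vertex group containing $w$. Next, compute a Grushko tree $T$ of $C$ relative to the conjugates of members of $\cA$ which it contains. The vertex groups of $T$ are elliptic in $T_0$. Hence they embed in $N$, and $w$ fills $(C,T)$.

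By Lemma \ref{lem:der}(3) and (T4), a derivation $\Pi\to\Q N$ which is inner on the members of $\cA$ restricts to a $T$-derivation of $C$. By (T1), all $T$-derivations arise in this way. So (C2) says that $U(C,T)\ne\Q N$. If $\kappa\ne1$, this holds by Proposition \ref{prop:fill}(2). If $\kappa=1$, the ideal has one explicit generator, and we check whether it is a nonzero multiple of a group element.
\end{proof}

\subsection{A dichotomy}

\begin{theorem}\label{thm:dich}
There are finitely many open rational polyhedral cones in $\Hom(Q,\R)$, which together contain all injective characters of $Q$, such that each of them lies either in $\Sigma^*(G)$ or in the cone of a certificate.
\end{theorem}

\begin{proof}
We first show that for every ordering there is a finite set $J$ of positive elements such that the cone $O_J=\{\chi\mid\chi>0\text{ on }J\}$ is of one of the two kinds. Let $U$ be the leading ideal of the ordering.

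Suppose that $1\in U$, and let $\alpha$ be an admissible cochain witnessing this. Choose a nontrivial positive monoid which contains $\supp(\delta\alpha)$, and finitely many translates of which cover $\supp\alpha$. Let $J$ be a finite set of positive generators. For $\chi\in O_J$, the entries of $\alpha$ lie in $\Nov{\chi}$, and $\delta\alpha$ is a unit of that ring. Hence $O_J\subset\Sigma^*(G)$.

Suppose that $1\notin U$. Take $\Psi_0$ from Corollary \ref{cor:data}, and take $\Psi$ and the $L_i$ from Theorem \ref{thm:prop}. Let $\Delta$ be the convex hull of $0$ and a nonempty finite set of negative elements. Choose it so large that $\Phi\supset\Psi_0\cup\Psi$ and $W_\Phi$ contains $q+L_i$ for all $q\in\Psi\cup\{0\}$ and all $i$. Then (C1) follows from Theorem \ref{thm:prop}, and (C2) from Corollary \ref{cor:data}(2). All elements of $\Phi$ are negative, so we may take $J=-\Phi$.

The orderings of $Q$ form a closed subspace of $\{+,-\}^{Q\setminus\{0\}}$, and those for which a given finite set is positive form an open subset. By compactness, finitely many sets $J$ serve for all orderings. An injective character defines an ordering, and so it lies in one of the corresponding cones $O_J$.
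\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:main}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) We show by induction on the rank of $Q$ that $\Hom(Q,\R)\setminus\Sigma^*(G)$ is a finite union of closed rational polyhedral cones. Rank zero is trivial. In general, consider the finitely many rational hyperplanes bounding the cones of Theorem \ref{thm:dich}. Each chamber of this arrangement contains an injective character. So either the chamber lies in $\Sigma^*(G)$, or its closure is disjoint from $\Sigma^*(G)$. Each hyperplane has the form $\Hom(Q',\R)$ for a free abelian quotient $Q'$ of smaller rank, and is covered by the induction hypothesis. Now take for $Q$ the maximal free abelian quotient of $G$.

(2) By (1), the set $\Sigma^*(G)\cap-\Sigma^*(G)$ is a finite intersection of finite unions of open rational half-spaces. Apply Proposition \ref{prop:free}.

(3) Take $\pi=\chi$. Search in parallel for an element $f$ as in \eqref{eq:init}, and for a certificate whose cone contains $\chi$. Both searches are effective, by the solvability of the word problem and Proposition \ref{prop:check}. By Theorem \ref{thm:dich} and Proposition \ref{prop:sound}, exactly one of them succeeds. Doing the same for $-\chi$ decides whether $\ker\chi$ is free.
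\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The cases where $r$ is trivial or a proper power can be recognized and are immediate. Let $Q$ be the maximal free abelian quotient of $G$. If $Q=0$, the answer is negative. Otherwise, we run two searches in parallel.

The first looks for an epimorphism $\chi\colon G\to\Z$ and elements $f_\pm\in I$ with $\init_{\pm\chi}f_\pm=1$. By \eqref{eq:init} and Proposition \ref{prop:free}, it succeeds exactly when $G$ is free-by-cyclic, and then $\ker\chi$ is free.

The second enumerates certificates, and stops when the cones found so far, together with their negatives, cover $\Hom(G,\R)$. This condition can be tested by linear programming. If the search stops, then $\Sigma^*(G)\cap-\Sigma^*(G)$ is empty by Proposition \ref{prop:sound}, and $G$ is not free-by-cyclic.

It remains to show that the second search stops whenever $G$ is not free-by-cyclic. In that case the open cone $\Sigma^*(G)\cap-\Sigma^*(G)$ has no rational points, so it is empty. Hence, for every injective character $\chi$ of $Q$, one of $\pm\chi$ lies in the cone of one of the finitely many certificates provided by Theorem \ref{thm:dich}. Injective characters are dense and these cones are closed. Together with their negatives, they therefore cover $\Hom(G,\R)$.
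\end{proof}

\section{A tropical bound and examples}\label{sect:ex}

Part of the complement of $\Sigma^*(G)$ is visible in the abelianization. Let $V\subset\Hom(G,\C^\times)$ be the common zero set of the abelianized Fox derivatives of $r$. Its tropicalization $\Trop(V)\subset\Hom(G,\R)$ is the closure of the set of characters $\val\circ\rho$, where $\rho$ runs through the points of $V$ over the field of complex Puiseux series. The valuation argument used for the Bieri--Neumann--Strebel--Renz invariants by Papadima and Suciu \cite{PS} and by Suciu \cite{Su} applies here as well.

\begin{proposition}\label{prop:trop}
The set $\Trop(V)$ is disjoint from $\Sigma^*(G)$.
\end{proposition}

\begin{proof}
Let $\chi=\val\circ\rho$. The linear extension of $\rho$ kills $I$. On the other hand, it sends any element with initial form $1$ to a series of valuation $0$. By \eqref{eq:init}, we have $\chi\notin\Sigma^*(G)$. Since $\Sigma^*(G)$ is open, we may pass to the closure.
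\end{proof}

\begin{example}
Let $G=\langle a,b,t\mid tat^{-1}bab^{-1}a^{-1}\rangle$, and put $c=tat^{-1}$. Every character kills $a$. The Fox derivatives with respect to $a$, $b$, and $t$ are $t+cb-1$, $c-a$, and $1-c$. Thus $V$ is the line $t+b=1$, and $\Trop(V)$ consists of the characters for which the minimum of $\chi(t)$, $\chi(b)$, and $0$ is attained at least twice. For any other character, the initial form of $t+cb-1$ is a unit. Hence $\Sigma^*(G)$ is the complement of the tropical line. An epimorphism $\chi\colon G\to\Z$ has free kernel exactly when $\chi(t)$, $\chi(b)$, and $0$ are distinct.
\end{example}

\begin{example}
Let $G=\langle a,t\mid tat^{-1}a^{-2}\rangle$, and let $\chi(t)=1$. Here $V=\{t=2\}$ and $\Trop(V)=\{0\}$, so Proposition \ref{prop:trop} gives no information. Write $a_q$ for the $a$-loop of index $q$; the cell $\tau_q$ imposes the relation $a_{q-1}=a_q^2$. Take $\Delta=[-1,0]$, with the single test graph $a_{-1}$. Condition (C1) holds because an element whose square is elliptic is itself elliptic. The ideal in (C2) is $(1+a)\Q N$, which is proper. This certificate shows that $\chi\notin\Sigma^*(G)$, in agreement with the fact that $\ker\chi\cong\Z[1/2]$.
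\end{example}

Our certificates exhaust the complement of $\Sigma^*(G)$ after finitely many steps, and this suffices for Theorem \ref{thm:A}. They do not tell us when the whole complement has been found, since the cochains which witness $1\in U$ may have infinite support.

\begin{question}
Is there an algorithm which, given a torsion-free one-relator group $G$, lists finitely many rational polyhedral cones whose union is the complement of $\Sigma^*(G)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ba} G.~Baumslag, \emph{Finitely generated cyclic extensions of free groups are residually finite}, Bull. Austral. Math. Soc. \textbf{5} (1971), 87--94.

\bibitem{BV} M.~Bekka, A.~Valette, \emph{Group cohomology, harmonic functions and the first $L^2$-Betti number}, Potential Anal. \textbf{6} (1997), 313--326.

\bibitem{BF} M.~Bestvina, M.~Feighn, \emph{Bounding the complexity of simplicial group actions on trees}, Invent. Math. \textbf{103} (1991), 449--469.

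\bibitem{BG} R.~Bieri, J.~Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984), 168--195.

\bibitem{BNS} R.~Bieri, W.~Neumann, R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem{Bro} S.D.~Brodski\u{\i}, \emph{Equations over groups, and groups with one defining relation}, Sibirsk. Mat. Zh. \textbf{25} (1984), no.~2, 84--103.

\bibitem{Br} K.S.~Brown, \emph{Trees, valuations, and the Bieri--Neumann--Strebel invariant}, Invent. Math. \textbf{90} (1987), 479--504.

\bibitem{DD} W.~Dicks, M.J.~Dunwoody, \emph{Groups acting on graphs}, Cambridge Stud. Adv. Math., vol.~17, Cambridge University Press, 1989.

\bibitem{Du} M.J.~Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. \textbf{38} (1979), 193--215.

\bibitem{FH} M.~Feighn, M.~Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. \textbf{149} (1999), 1061--1077.

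\bibitem{Fi1} S.P.~Fisher, \emph{On the cohomological dimension of kernels of maps to $\Z$}, preprint (2024).

\bibitem{Fi2} S.P.~Fisher, \emph{Novikov cohomology, finite domination, and cohomological dimension}, preprint (2025).

\bibitem{FL} S.P.~Fisher, M.~Linton, \emph{On the Novikov cohomology of HNN extensions}, arXiv:2611.37821.

\bibitem{FT} S.~Friedl, S.~Tillmann, \emph{Two-generator one-relator groups and marked polytopes}, Ann. Inst. Fourier \textbf{70} (2020), 831--879.

\bibitem{Hi} G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc. \textbf{46} (1940), 231--248.

\bibitem{Ho} J.~Howie, \emph{On pairs of $2$-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

\bibitem{JKS} A.~Jaikin-Zapirain, M.~Kudlinska, P.~S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem{JL} A.~Jaikin-Zapirain, D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

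\bibitem{KM} O.~Kharlampovich, A.~Miasnikov, \emph{Model theory and algorithms for one-relator groups}, arXiv:2610.25305.

\bibitem{Ki} D.~Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. \textbf{219} (2020), 1009--1068.

\bibitem{KL} D.~Kielak, M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. \textbf{34} (2024), 1580--1608.

\bibitem{LN} M.~Linton, C.-F.~Nyberg-Brodda, \emph{The theory of one-relator groups: history and recent progress}, arXiv:2501.18306.

\bibitem{LS} R.C.~Lyndon, P.E.~Schupp, \emph{Combinatorial group theory}, Springer-Verlag, 1977.

\bibitem{Mo} D.I.~Moldavanski\u{\i}, \emph{Certain subgroups of groups with one defining relation}, Sibirsk. Mat. Zh. \textbf{8} (1967), 1370--1384.

\bibitem{MR} T.~Mora, L.~Robbiano, \emph{The Gr\"obner fan of an ideal}, J. Symbolic Comput. \textbf{6} (1988), 183--208.

\bibitem{OAI} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint (2026), \texttt{github.com/openai/math}.

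\bibitem{PS} S.~Papadima, A.I.~Suciu, \emph{Bieri--Neumann--Strebel--Renz invariants and homology jumping loci}, Proc. Lond. Math. Soc. \textbf{100} (2010), 795--834.

\bibitem{PT} J.~Peterson, A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem{Si} A.S.~Sikora, \emph{Topology on the spaces of orderings of groups}, Bull. London Math. Soc. \textbf{36} (2004), 519--526.

\bibitem{Su} A.I.~Suciu, \emph{Sigma-invariants and tropical varieties}, Math. Ann. \textbf{380} (2021), 1427--1463.

\bibitem{To} N.~Touikan, \emph{Detecting geometric splittings in finitely presented groups}, Trans. Amer. Math. Soc. \textbf{370} (2018), 5635--5704.

\end{thebibliography}
\end{document}
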